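\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\p}{\partial}
\newcommand{\LL}{{\cal L}}
\newcommand{\G}{{\cal G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Values of Brownian frontier correlations:\\
Coulomb gas integrals for SLE and CLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N$, we compute the probability that $N$ given points lie on
prescribed sides of chordal $SLE_{8/3}$, and the Brownian loop measure of the
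loops whose frontier surrounds $N$ given points. These are the
finite-dimensional distributions of the Brownian frontier. They are expressed
through absolutely convergent $N$-fold integrals of Dotsenko--Fateev type.

For $8/3<\kappa<4$, we prove that the same integrals are the $N$-point
functions of the spin field of the nested conformal loop ensemble
$CLE_\kappa$, that is, of the parity of the number of loops around a point.
This confirms, in the continuum, the Coulomb gas prediction for the dilute
$O(n)$ model with $0<n<2$. In particular, these correlation functions satisfy
the Belavin--Polyakov--Zamolodchikov equations at interior points.

The proofs use a martingale for chordal SLE, and an exploration of the loop
ensemble that separates the points while keeping away from them.
\end{abstract}

\tableofcontents

\section{Introduction}

Lawler, Schramm and Werner \cite{LSW2} computed the intersection exponents of
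planar Brownian motion. Together with \cite{LSWan}, their work shows that the
Brownian frontier has dimension $4/3$. The exponents had been predicted by
conformal field theory, in which an exponent is only the first piece of data.
The theory also predicts formulas for correlation functions of arbitrarily
many points \cite{BPZ,DF}. In the present paper we prove these formulas for
the Brownian frontier, and for the spin field of the conformal loop ensembles
with $8/3<\kappa<4$.

We begin with the integrals. Fix $\kappa\in(0,4)$ and put
$$
b=\frac\kappa4,\qquad \lambda=\frac{3\kappa}8-1 .
$$
Let $\pi$ be the probability measure on $(-1,1)$ with density proportional to
$(1-u^2)^{-b}$. Let $z_j=x_j+iy_j$, $1\le j\le N$, be points of the upper
half-plane $\HH$ with $x_1<\dots<x_N$. For $u\in(-1,1)^N$ set
$w_j=x_j+iy_ju_j$, and for $j<k$ set
\begin{equation}\label{K}
K_{jk}=\frac{|z_k-z_j|^b\,|z_k-\bar z_j|^b\,(w_k-w_j)^{2b}}
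{(z_k-w_j)^b(\bar z_k-w_j)^b(w_k-z_j)^b(w_k-\bar z_j)^b}\,.
\end{equation}
The differences in parentheses have positive real part, and we take principal
powers. Write
$$
\langle f\rangle=\prod_j(2y_j)^{-\lambda}
\int f(w)\prod_{j<k}K_{jk}\ \pi(du_1)\cdots\pi(du_N),
$$
and define, for $x\in\R$,
\begin{equation}\label{Z}
Z(z)=\langle1\rangle,\qquad
Z(x;z)=\Bigl\langle\prod_j\frac{w_j-x}{|z_j-x|}\Bigr\rangle .
\end{equation}
We shall see that both functions extend to real analytic, symmetric functions
of $N$ distinct points of $\HH$. For a simply connected domain $D\ne\C$ and a
conformal map $\phi:D\to\HH$, the quantity
$$
Z_D(z)=\prod_j|\phi'(z_j)|^\lambda\;Z\bigl(\phi(z_1),\dots,\phi(z_N)\bigr)
$$
turns out not to depend on $\phi$. We write $z_S=(z_j)_{j\in S}$ for
$S\subset\{1,\dots,N\}$. All these functions equal $1$ when there are no
points.

Our first result gives the law of $SLE_{8/3}$, the curve that describes the
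Brownian frontier locally \cite{LSW3}.

\begin{theorem}\label{main1}
Let $\eta$ be chordal $SLE_{8/3}$ in $\HH$ from $x$ to $\infty$. Put
$\sigma_j=1$ if $z_j$ is to the right of $\eta$, and $\sigma_j=-1$ otherwise.
Then, for all $N$ and with $\kappa=8/3$ in (\ref{Z}),
$$
\E[\sigma_1\cdots\sigma_N]=Z(x;z).
$$
Consequently, for every $s\in\{-1,1\}^N$,
$$
\PP[\sigma_j=s_j\hbox{ for all }j]
=2^{-N}\sum_{S}Z(x;z_S)\prod_{j\in S}s_j .
$$
\end{theorem}

In particular, $\prod_j|z_j-x|\,\E[\sigma_1\cdots\sigma_N]$ is a polynomial
in the starting point $x$.

Next, let $\mu_D$ be the Brownian loop measure in $D$, normalized as in
\cite{LW}. The frontier of a loop is its outer boundary, and the image of
$\mu_D$ under this operation is Werner's measure on self-avoiding loops
\cite{W}. Let $\dot Z_D$ denote $\p_\kappa Z_D$ at $\kappa=8/3$.

\begin{theorem}\label{main2}
For every simply connected $D\neq\C$ and all distinct $z_1,\dots,z_N\in D$,
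$N\ge2$,
$$
\mu_D[\hbox{the frontier surrounds }z_1,\dots,z_N]
=\frac{2^{4-N}}{15}\sum_S(-1)^{|S|}\dot Z_D(z_S).
$$
\end{theorem}

By inclusion--exclusion, this gives the mass of the loops that surround any
prescribed set of two or more of the points and none of the others. These
masses are the unknown quantities in the correlation functions of the
layering model of \cite{CGK}.

Now let $8/3<\kappa<4$, and consider the nested $CLE_\kappa$ in $D$. Its
outermost loops are the frontiers of the outermost clusters of a Brownian
loop soup \cite{SW}. It is the conjectured scaling limit of the dilute $O(n)$
model with $n=-2\cos(4\pi/\kappa)\in(0,2)$. Count the loops around $z$ whose
interior has conformal radius greater than $\epsilon$ as seen from $z$. Let
$\sigma_\epsilon(z)$ be $1$ if their number is even and $-1$ if it is odd.

\begin{theorem}\label{main3}
Let $8/3<\kappa<4$. For every simply connected $D\neq\C$, every $N$, and all
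distinct $z_1,\dots,z_N\in D$,
$$
\lim_{\epsilon_1,\dots,\epsilon_N\to0}
\E\Bigl[\prod_j\epsilon_j^{-\lambda}\sigma_{\epsilon_j}(z_j)\Bigr]
=c_\kappa^N\,Z_D(z),\qquad
c_\kappa=\frac{(\kappa-2)\cot(4\pi/\kappa)}{\pi\lambda}>0 .
$$
\end{theorem}

Let $\zeta_1,\dots,\zeta_{2N}$ denote $z_1,\bar z_1,\dots,z_N,\bar z_N$, and
let $\p_p=\p/\p\zeta_p$.

\begin{corollary}\label{bpz}
For $D=\HH$, the limit $F$ in Theorem \ref{main3} satisfies, for every $p$,
\begin{equation}\label{BPZ}
\frac8\kappa\,\p_p^2F+\sum_{q\ne p}\Bigl(\frac{2}{\zeta_q-\zeta_p}\,\p_q
-\frac{\lambda}{(\zeta_q-\zeta_p)^2}\Bigr)F=0 .
\end{equation}
\end{corollary}

These are the null-vector equations of \cite{BPZ}. They are also the
equations for partition functions of multiple $SLE_{16/\kappa}$, imposed here
at points off the real line. At $\kappa=8/3$ the dual process is $SLE_6$,
through which the exponents were computed in \cite{LSW2}.

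Let us describe what was known. Theorem \ref{main1} for $N=1$ is Schramm's
formula \cite{S}. The case $N=2$ was predicted by Simmons and Cardy \cite{SC}
and proved by Beliaev and Johansson Viklund \cite{BV}. Theorem \ref{main2}
for $N=2$ was predicted by Gamsa and Cardy \cite{GC} and proved by Han, Wang
and Zinsmeister \cite{HWZ}. The identification of the spin field with a
degenerate field is also made in \cite{GC}. For $N=1$, Theorem \ref{main3}
follows from \cite{SSW}. Spin correlations of all orders were known for the
Ising model, which corresponds to $\kappa=3$ \cite{CHI}, and $\kappa=4$ can
be studied through the Gaussian free field (see \cite{AL} for recent work).
For general $\kappa$, three-point nesting statistics on the sphere were
computed with Liouville quantum gravity in \cite{ACSW}; see also \cite{MW}
for an approach to CLE integrability by martingales. To our knowledge, none
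of the three theorems was known for general $N$.

The integrals are those of Dotsenko and Fateev \cite{DF}. With all marked
points on the real line, they have been studied in depth by Dub\'edat
\cite{D}, Flores and Kleban \cite{FK}, and Kyt\"ol\"a and Peltola \cite{KP}.
The algebraic identities in Section \ref{S3} are variants of identities in
these works, and we include their short proofs. What we add is the
probabilistic identification. It depends on the choice of contours: when each
$\bar z_j$ is joined to $z_j$ by a segment, the integral is single-valued and
obeys uniform bounds, so that it yields a uniformly integrable martingale.

All our results concern continuum objects. We prove nothing about the
convergence of lattice models. We also do not treat $\kappa\ge4$, where the
integrability used below fails.

Section \ref{S2} collects the results that we quote. Section \ref{S3} is
devoted to the integrals. Theorems \ref{main1}, \ref{main2} and \ref{main3}
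are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\section{Preliminaries}\label{S2}

\subsection{Notation}

The unit disk is denoted by $\U$, and $B(z,r)$ is the open disk with center
$z$ and radius $r$. If $U$ is an open set with simply connected components,
$r(z;U)$ is the conformal radius at $z$ of the component containing $z$. Thus
$r(z_j;\HH)=2y_j$. We let $Z_U(z)$ be the product, over the components $D$ of
$U$, of $Z_D$ evaluated at the points lying in $D$.

Points of $D$ are \emph{$d$-separated} if their mutual hyperbolic distances
are at least $d$. Separation is preserved when the domain decreases. Loewner
chains in $\HH$ are normalized by $\p_tg_t=2/(g_t-W_t)$.

\subsection{Chordal SLE and bubbles}

For $\kappa<4$, chordal $SLE_\kappa$ is a simple curve $\eta$, transient in
$\HH$ \cite{RS}. As $t\to\infty$, $\arg(g_t(z)-W_t)$ tends to $0$ if $z$ is
to the right of $\eta$, and to $\pi$ if it is to the left \cite{S}.

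The multi-point estimate of Rezaei and Zhan \cite[Theorem 1.1]{RZ} implies
that, for $d$-separated points of $\HH$,
$$
\PP[\dist(z_j,\eta)\le\epsilon_jy_j\hbox{ for all }j]
\le C\prod_j\epsilon_j^{1-\kappa/8},\qquad C=C(\kappa,N,d).
$$
By Koebe's theorem and conformal invariance, for $SLE_\kappa$ in any simply
connected $D$, any $d$-separated points and $0\le\beta<1-\kappa/8$,
\begin{equation}\label{RZ}
\E\prod_j\Bigl(\frac{r(z_j;D)}{r(z_j;D\setminus\eta)}\Bigr)^{\beta}
\le C(\kappa,\beta,N,d).
\end{equation}
Note that $\lambda<1-\kappa/8$ precisely when $\kappa<4$.

The $SLE_{8/3}$ bubble measure ${\cal B}_x$ is the limit, as $\delta\to0$, of
$\delta^{-2}$ times the law of $SLE_{8/3}$ in $\HH$ from $x+\delta$ to $x$.
The convergence holds for the event that the curve separates a given point
from $\infty$ and passes on prescribed sides of finitely many others. The
measure ${\cal B}_x$ is $5/8$ times the frontier of the Brownian bubble
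measure \cite{LSW3} (see also \cite{GT,BV}). Decomposing Brownian loops
according to the first point of a slit that they contain \cite{LW}, one gets,
for every set $A$ of frontiers,
\begin{equation}\label{bubble}
\mu_\HH[\hbox{the frontier is in $A$ and meets }\gamma(0,T]]
=\frac{16}5\int_0^T{\cal B}_{W_t}[g_t(A)]\,dt .
\end{equation}
Here $\gamma$ is a simple curve with Loewner maps $g_t$ and driving function
$W$.

\subsection{Conformal loop ensembles}\label{CLE}

Let $8/3<\kappa<4$. From now on, CLE means the nested $CLE_\kappa$. We use
the following facts.

\medskip\noindent{\bf Loop soups.} The outermost loops of a CLE are the outer
boundaries of the outermost clusters of a subcritical Brownian loop soup.
Given them, their interiors carry independent CLEs. The loops are simple,
disjoint and locally finite. If a closed set is attached to the boundary, and
the outermost loops meeting it are removed together with their interiors,
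then the remaining components carry independent CLEs \cite{SW}. For a fixed
point $z$ and radius $R$, the probability that a cluster meets both
$\p B(z,R)$ and $B(z,\rho)$ tends to $0$ with $\rho$ \cite{JLQ}.

\medskip\noindent{\bf Conformal radii.} The decrements of the logarithm of
the conformal radius along the successive loops around a point are i.i.d.
With $a=4/\kappa$, their common law has the transform \cite{SSW}
\begin{equation}\label{SSW}
\E[e^{sT}]=\frac{-\cos\pi a}{\cos\pi\xi(s)},\qquad
\xi(s)=\sqrt{(1-a)^2+2as},\qquad \operatorname{Re}s\le0 .
\end{equation}

\medskip\noindent{\bf Exploration.} The symmetric $SLE_\kappa(\kappa-6)$
process \cite{Sh,SW,WW,MSW} is a Loewner chain $(H_t)$ in $\HH$ started at
$0$. It has a continuous driving function $W_t$ and a marked point on the
boundary of the hull, with image $V_t$. The process $|W-V|/\sqrt\kappa$ is an
instantaneously reflected Bessel process of dimension $3-8/\kappa\in(0,1)$.
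The chain can be coupled with a CLE so that each excursion of $W-V$ traces an
outermost loop. At a stopping time, the rest of the loop being traced, if
there is one, is a chordal $SLE_\kappa$ from the tip to the marked point. We
call it the \emph{closing chord}. Given the hull and this chord, the
unexplored domains, including the interior of the loop, carry independent
CLEs.

\section{The Coulomb gas integrals}\label{S3}

\subsection{Statement}

Throughout this section $0<\kappa<4$, so that $0<b<1$. Put
$$
\LL_n=\sum_p\Bigl(\zeta_p^{n+1}\p_p+\frac{(n+1)\lambda}2\,\zeta_p^n\Bigr),
\qquad n\ge-1 .
$$

\begin{proposition}\label{prop}
The functions $Z(z)$ and $Z(x;z)$ extend to real analytic, symmetric
functions of $N$ distinct points of $\HH$, with the following properties.

(i) $Z(z)$ satisfies (\ref{BPZ}), and
\begin{equation}\label{PDE}
\Bigl[\frac\kappa2\,\p_x^2+\sum_p\Bigl(\frac2{\zeta_p-x}\,\p_p
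-\frac\lambda{(\zeta_p-x)^2}\Bigr)\Bigr]Z(x;z)=0 .
\end{equation}

(ii) $Z(z)=\prod_j|\phi'(z_j)|^\lambda Z(\phi(z))$ for every conformal
automorphism $\phi$ of $\HH$.

(iii) As $x\to\mp\infty$, locally uniformly in $z$,
\begin{equation}\label{expand}
(\pm1)^NZ(x;z)=Z(z)+x^{-2}Z_2(z)+O(|x|^{-3}),
\end{equation}
where
\begin{equation}\label{ward}
(3\kappa-8)Z_2=2\LL_2Z .
\end{equation}

(iv) If $\kappa=8/3$, then $Z(z)\equiv1$.
\end{proposition}

We first prove the analytic extension, then the differential identities, and
finally some bounds that will be needed throughout the paper.

\subsection{Moving the contours}

Let $I_j$ be the segment $[\bar z_j,z_j]$. Up to a constant factor,
$\langle f\rangle$ is the integral of $f\Phi$ over
$I_1\times\dots\times I_N$, where
$$
\Phi=\prod_{p<q}(\zeta_q-\zeta_p)^{b/2}\prod_{p,k}(w_k-\zeta_p)^{-b}
\prod_{k<l}(w_l-w_k)^{2b}.
$$
Replacing each segment by a thin Pochhammer contour around it multiplies the
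integral by a nonzero constant. The new contours are closed and mutually
disjoint, and avoid the $\zeta_p$. Hence the integral is holomorphic in the
$\zeta_p$, regarded as independent variables, and can be differentiated under
the integral sign. Moreover,
\begin{equation}\label{stokes}
\int\p_{w_k}(R\,\Phi)\,dw=0
\end{equation}
for every rational $R$ with poles only where $w_l=w_m$ or $w_l=\zeta_p$.

It is useful to write (\ref{K}) in a form that does not refer to the order of
the real parts. For a pair $j,k$ with $y_k\le y_j$, the corresponding factor
is $K_{jk}=A_{jk}B_{jk}$, where
\begin{equation}\label{AB}
A_{jk}=\Bigl(\frac{(w_j-w_k)^2}{(w_j-z_k)(w_j-\bar z_k)}\Bigr)^b,\qquad
B_{jk}=\Bigl(\frac{|z_j-z_k|\,|z_j-\bar z_k|}{(w_k-z_j)(w_k-\bar z_j)}\Bigr)^b .
\end{equation}
Here $A_{jk}$ is holomorphic in $w_j\notin I_k$ and equals $1$ at infinity.
The factor $B_{jk}$ is holomorphic in $w_k$ off the half-lines
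$\{x_j+it:|t|\ge y_j\}$, and is positive for real $w_k$.

\begin{lemma}\label{wall}
If $f$ is a symmetric polynomial, then $\langle f\rangle$ extends to a real
analytic function of $N$ distinct points of $\HH$.
\end{lemma}

\begin{proof}
The function is defined on each chamber in which the real parts are distinct
and have a given order. By bending the contours, it continues analytically to
a neighborhood of any configuration of distinct points on the boundary of the
chamber. It suffices to show that the continuations from two adjacent
chambers agree at generic points of their common wall.

So suppose that $x_j=x_k$ and $y_k<y_j$, and that there is no other
coincidence of real parts. By (\ref{AB}), the two continuations have the same
integrand. The contour of $w_j$ passes to the left of $I_k$ in one of them,
and to the right in the other. Their difference is the integral in which
$w_j$ runs around $I_k$. Shrink this loop onto $I_k$, and write
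$w_j=x_k+iy_kv$. The boundary values of $A_{jk}$ on the two sides of $I_k$
are
$$
e^{\pm i\pi b\sgn(v-u_k)}\,|v-u_k|^{2b}(1-v^2)^{-b}.
$$
The remaining factors involving $w_j$ or $w_k$ are $(1-u_k^2)^{-b}$ and a
function that is holomorphic near $I_k\times I_k$ and symmetric in
$(w_j,w_k)$. The difference is therefore an integral of $\sgn(v-u_k)$ times a
symmetric function of $(v,u_k)$, and it vanishes.
\end{proof}

\subsection{Differential identities}

In proving identities between analytic functions, we may assume that the real
parts are distinct.

\medskip\noindent{\bf Proof of Proposition \ref{prop}(i).}
We use the elementary identity behind the martingales of \cite{SWi}. If
$$
\Psi=\prod_i(v_i-x)^{\rho_i/\tilde\kappa}
\prod_{i<l}(v_i-v_l)^{\rho_i\rho_l/(2\tilde\kappa)},
$$
then direct differentiation gives
\begin{equation}\label{coulomb}
\frac{\tilde\kappa}2\,\p_x^2\Psi+\sum_i\Bigl(\frac2{v_i-x}\,\p_{v_i}
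-\frac{\rho_i(\rho_i+4-\tilde\kappa)}{2\tilde\kappa\,(v_i-x)^2}\Bigr)\Psi=0 .
\end{equation}
Take $\tilde\kappa=\kappa$, with $\rho=-\kappa/2$ at each $\zeta_p$ and
$\rho=\kappa$ at each $w_k$. Then
$\Psi=\Phi\prod_k(w_k-x)\prod_p(\zeta_p-x)^{-1/2}$ is the integrand of
$Z(x;z)$. The coefficient $\rho(\rho+4-\tilde\kappa)/(2\tilde\kappa)$ equals
$\lambda$ at $\zeta_p$ and $2$ at $w_k$. The terms belonging to $w_k$ thus
add up to $\p_{w_k}(2\Psi/(w_k-x))$, and (\ref{stokes}) gives (\ref{PDE}).

Next take $\tilde\kappa=16/\kappa$ and $x=\zeta_p$, with $\rho=2$ at the
other $\zeta_q$ and $\rho=-4$ at each $w_k$. Then $\Psi=\Phi$, and the
coefficients are again $\lambda$ and $2$. This gives (\ref{BPZ}). \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop}(ii).}
Let $P(v)=\prod_p(v-\zeta_p)$ and $Q(v)=\prod_k(v-w_k)$. Then
\begin{align*}
\p_{w_k}\Bigl(\frac{P(w_k)}{Q'(w_k)^2}\,\Phi\Bigr)
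&=(1-b)\,\frac{P(w_k)}{Q'(w_k)^2}
\Bigl(\frac{P'(w_k)}{P(w_k)}-\sum_{l\ne k}\frac2{w_k-w_l}\Bigr)\Phi\\
&=(1-b)\,\Phi\ \operatorname{Res}_{v=w_k}\frac{P(v)}{Q(v)^2}\,.
\end{align*}
The residues add up to $2\sum_kw_k-\sum_p\zeta_p$. Hence, by (\ref{stokes}),
\begin{equation}\label{mean}
\Bigl\langle\sum_k(w_k-x_k)\Bigr\rangle=0 .
\end{equation}
On the other hand, logarithmic differentiation gives
$$
\LL_1\Phi+\sum_k\p_{w_k}(w_k^2\Phi)
=(1-b)\Bigl(2\sum_kw_k-\sum_p\zeta_p\Bigr)\Phi .
$$
Therefore $\LL_1Z=0$. Covariance under translations and dilations is evident
from the definition, and gives $\LL_{-1}Z=\LL_0Z=0$. These three equations
are the infinitesimal form of (ii). \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop}(iii).}
Expanding the insertion in (\ref{Z}) for large $|x|$ gives a locally
uniformly convergent series
$$
(\pm1)^NZ(x;z)=\sum_{m\ge0}x^{-m}Z_m(z).
$$
Here $Z_0=Z$, and $Z_1=0$ by (\ref{mean}). Translation and scale covariance
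give $\LL_{-1}Z_3=2Z_2$ and $\LL_0Z_2=2Z_2$. The operator in (\ref{PDE})
equals $\frac\kappa2\p_x^2-2\sum_{m\ge0}x^{-m-1}\LL_{m-1}$. Its coefficient
of $x^{-4}$ on the series is
$$
3\kappa Z_2-2\bigl(\LL_{-1}Z_3+\LL_0Z_2+\LL_1Z_1+\LL_2Z\bigr)
=(3\kappa-8)Z_2-2\LL_2Z,
$$
and it must vanish. \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop}(iv).}
When $\kappa=8/3$ we have $\lambda=0$, and (\ref{ward}) gives $\LL_2Z=0$. The
relation $[\LL_1,\LL_n]=(n-1)\LL_{n+1}$ then shows that
$\sum_p\zeta_p^m\p_pZ=0$ for all $m\ge0$. The $\zeta_p$ are distinct, so
$\p_pZ=0$ for every $p$, and $Z$ is constant. Sending all the $y_j$ to $0$
with the $x_j$ fixed shows that the constant is $1$. \qed

\subsection{Bounds and factorization}

\begin{lemma}\label{bound}
Let $1<q<1/b$. Over $d$-separated configurations with distinct real parts,
$\prod_{j<k}K_{jk}$ is bounded in $L^q(\pi^{\otimes N})$. Moreover,
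$K_{jk}\to1$ in measure as the hyperbolic distance between $z_j$ and $z_k$
tends to infinity.
\end{lemma}

\begin{proof}
Use (\ref{AB}), with $y_k\le y_j$. Both $|w_k-z_j|$ and $|w_k-\bar z_j|$ are
at least $|z_j-z_k|$, and one of them is at least
$|z_j-x_k|\ge|z_j-\bar z_k|/2$. Thus $|B_{jk}|\le2^b$. Also $|w_j-w_k|$ is at
most the larger of $|w_j-z_k|$ and $|w_j-\bar z_k|$, so
$$
|A_{jk}|\le\Bigl(1+\frac{2y_k}{\dist(w_j,\{z_k,\bar z_k\})}\Bigr)^b .
$$
This bound involves only $u_j$. For some $c=c(d)>0$, the $2N$ disks of radius
$cy_k$ around $z_k$ and $\bar z_k$ are disjoint. For fixed $j$, at most one
of these bounds is therefore large at any given $u_j$. When $w_j$ lies in a
disk belonging to $k\ne j$, it is outside the disks belonging to $j$, so the
density of $\pi$ at $u_j$ is bounded. As $qb<1$, the $q$-th power of the
product over $k$ has bounded integral in $u_j$. Multiplying over $j$ proves
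the first assertion.

If the hyperbolic distance tends to infinity, then $y_k/|z_j-z_k|\to0$. Hence
$B_{jk}\to1$ uniformly, and $y_k/|w_j-x_k|\to0$ in measure. The latter
implies that $A_{jk}\to1$ in measure.
\end{proof}

Let $\theta_j=\arg(z_j-x)$. Then
$(w_j-x)/|z_j-x|=\cos\theta_j+iu_j\sin\theta_j$, which has modulus at most
$1$. So, for $d$-separated points and any signs $s_j$,
\begin{align}
|Z(z)|+|Z(x;z)|&\le C\prod_j(2y_j)^{-\lambda},\label{b1}\\
\Bigl|Z(x;z)-Z(z)\prod_js_j\Bigr|&\le C\prod_j(2y_j)^{-\lambda}
\sum_j\bigl(|\cos\theta_j-s_j|+\sin\theta_j\bigr).\label{b2}
\end{align}
By continuity, these inequalities also hold when real parts coincide.

\begin{lemma}\label{cont}
Let $D_n\ne\C$ be decreasing simply connected domains, and suppose that
$z_1,\dots,z_N$ lie in the interior $U$ of $\bigcap_nD_n$. Then
$Z_{D_n}(z)\to Z_U(z)$ and $\dot Z_{D_n}(z)\to\dot Z_U(z)$.
\end{lemma}

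\begin{proof}
Group the points according to the components of $U$. By Carath\'eodory's
kernel theorem, the conformal radii converge, and so does each group as a
configuration in the hyperbolic plane. Distances between different groups
tend to infinity. Map $D_n$ onto $\HH$ so that the real parts are distinct.
By Lemma \ref{bound}, deleting the factors $K_{jk}$ that join different
groups changes $\int\prod K_{jk}\,d\pi^{\otimes N}$ by $o(1)$. What remains
is the product of the corresponding integrals for the groups. These converge,
by continuity and M\"obius invariance.

The bound of Lemma \ref{bound} also holds for $\kappa$ in a complex
neighborhood of $8/3$, since the arguments of the differences in (\ref{K})
are bounded. Vitali's theorem gives convergence of the derivatives.
\end{proof}

\section{Chordal SLE}\label{S4}

\begin{theorem}\label{chord}
Let $0<\kappa<4$, let $\eta$ be chordal $SLE_\kappa$ in $\HH$ from $x$ to
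$\infty$, and define $\sigma_j$ as in Theorem \ref{main1}. Then
$$
\E\bigl[\sigma_1\cdots\sigma_N\,Z_{\HH\setminus\eta}(z)\bigr]=Z(x;z).
$$
\end{theorem}

\begin{proof}
Let $D_t=\HH\setminus\eta[0,t]$ and
$$
M_t=\prod_j|g_t'(z_j)|^\lambda\;Z\bigl(W_t;g_t(z_1),\dots,g_t(z_N)\bigr).
$$
It\^o's formula and (\ref{PDE}) show that $M$ is a local martingale. The
points $g_t(z_j)$ stay $d$-separated for a fixed $d>0$. By (\ref{b1}),
$|M_t|\le C\prod_jr(z_j;D_t)^{-\lambda}$. This is bounded if $\lambda\le0$.
Otherwise it is at most $C\prod_jr(z_j;\HH\setminus\eta)^{-\lambda}$, which
is integrable by (\ref{RZ}). Hence $M$ is a uniformly integrable martingale.

As $t\to\infty$, the cosine of $\arg(g_t(z_j)-W_t)$ tends to $\sigma_j$. By
(\ref{b2}), $M_t-\sigma_1\cdots\sigma_NZ_{D_t}(z)\to0$. By Lemma \ref{cont},
$Z_{D_t}(z)\to Z_{\HH\setminus\eta}(z)$. The theorem is now the identity
$\E[M_\infty]=M_0$.
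\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}.}
For $\kappa=8/3$, Proposition \ref{prop}(iv) gives
$Z_{\HH\setminus\eta}=1$. The second formula follows by expanding
$\prod_j(1+s_j\sigma_j)/2$. \qed

\medskip

We shall also need short chords. Let $\eta$ be $SLE_\kappa$ in $\HH$ from
$a$ to $a'$, where $a,a'\in\R$. Put $s_j=-1$ if $\eta$ separates $z_j$ from
$\infty$, and $s_j=1$ otherwise. Apply Theorem \ref{chord} after the map
$v\mapsto-1/(v-a')$, which sends $a$ to $x=-1/(a-a')$. We have
$s_j=\sigma_j$ when $x<0$ and $s_j=-\sigma_j$ when $x>0$. Thus
(\ref{expand}) and M\"obius covariance give
\begin{equation}\label{short}
\E\bigl[s_1\cdots s_N\,Z_{\HH\setminus\eta}(z)\bigr]=Z(z)+O(|a-a'|^2),
\end{equation}
uniformly for bounded $a'$ and for $z$ in a compact set of configurations.

\section{The Brownian frontier}\label{S5}

We obtain Theorem \ref{main2} by integrating the bubble measure along a slit,
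a method used for one and two points in \cite{GT,HWZ}.

\medskip\noindent{\bf Proof of Theorem \ref{main2}.}
By conformal invariance, we may assume that $D=\HH$ and that a vertical line
$\gamma$ avoids the points and divides them into two nonempty groups. Grow
$\gamma$ from the real axis, and let $D_t=\HH\setminus\gamma(0,t]$. For
nonempty $S$, let $O_S$ be the set of simple loops that surround an odd
number of the points $z_S$. We claim that
\begin{equation}\label{odd}
\frac d{dt}\dot Z_{D_t}(z_S)=6\,{\cal B}_{W_t}[g_t(O_S)] .
\end{equation}

To see this, fix $t$ and use the coordinate $v=-1/(g_t-W_t)$, in which the
tip of the slit is at $\infty$. Let $v_S$ be the images of the points. In
this coordinate the Loewner flow at time $t$ is the vector field $-2v^3$.
For every $\kappa$, (\ref{ward}) therefore gives
$$
\frac d{dt}Z_{D_t}(z_S)=-2J\,\LL_2Z(v_S)=-(3\kappa-8)\,J\,Z_2(v_S),
\qquad J=\prod_{j\in S}|v'(z_j)|^\lambda .
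$$
Differentiating in $\kappa$ at $8/3$ shows that the left side of (\ref{odd})
is $-3Z_2(v_S)$. On the other hand, the chord from $W_t+\delta$ to $W_t$
becomes a chord from $-1/\delta$ to $\infty$. The region that it cuts off is
the one on its left. By Theorem \ref{main1} and (\ref{expand}),
$$
-2\,{\cal B}_{W_t}[g_t(O_S)]
=\lim_{\delta\to0}\delta^{-2}\bigl(Z(-1/\delta;v_S)-1\bigr)=Z_2(v_S).
$$
This proves (\ref{odd}).

Combining (\ref{odd}) with (\ref{bubble}), we get
$$
\mu_\HH[\hbox{the frontier is in $O_S$ and meets }\gamma(0,t]]
=\frac8{15}\bigl(\dot Z_{D_t}(z_S)-\dot Z_\HH(z_S)\bigr).
$$
The indicator that a loop surrounds all $N$ points equals
$-2^{1-N}\sum_{S\neq\emptyset}(-1)^{|S|}1_{O_S}$. Hence the mass of the
frontiers that surround all the points and meet $\gamma(0,t]$ is
$$
\frac{2^{4-N}}{15}\sum_S(-1)^{|S|}
\bigl(\dot Z_\HH(z_S)-\dot Z_{D_t}(z_S)\bigr).
$$
Let $t\to\infty$. Every frontier that surrounds all the points meets
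$\gamma$. By Lemma \ref{cont} and Proposition \ref{prop}(iv),
$\dot Z_{D_t}(z_S)$ tends to a sum of two terms, each depending only on the
part of $S$ in one of the two groups. Both groups are nonempty, so the
alternating sum of these limits is zero. \qed

\medskip\noindent{\bf Remark.}
For $N=2$, put $\chi=4y_1y_2/|z_1-\bar z_2|^2$. By M\"obius covariance,
(\ref{BPZ}) reduces to a hypergeometric equation, and the integral selects
the solution that is analytic at $\chi=0$:
$$
Z(z_1,z_2)=\bigl(4y_1y_2(1-\chi)\bigr)^{-\lambda}\,
{}_2F_1(1-b,\,2-3b;\,2-2b;\,\chi).
$$
Theorem \ref{main2} then gives the mass
$$
-\tfrac1{10}\bigl(\log(1-\chi)
+\chi\;{}_3F_2(1,1,\tfrac43;\,2,\tfrac53;\,\chi)\bigr),
$$
which is the formula of \cite{GC,HWZ}.

\section{Spin correlations of CLE}\label{S6}

\subsection{Statement}

In this section $8/3<\kappa<4$, so that $0<\lambda<1-\kappa/8$. We take
$D=\U$. This is no loss of generality, because a conformal map $\phi$
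multiplies all conformal radii at $z_j$ by exactly $|\phi'(z_j)|$.

A \emph{state} consists of a $\sigma$-field $\G$ and $\G$-measurable simply
connected domains $U_j\ni z_j$, any two of which are equal or disjoint,
coupled with the CLE as follows. Every loop that meets $U_j$ is contained in
it. The loops around $z_j$ that are not contained in $U_j$ are
$\G$-measurable. Given $\G$, the distinct domains $U_j$ carry independent
CLEs.

For a state, let $s_j=\pm1$ be the parity of the number of loops around
$z_j$ that are not contained in $U_j$, and put
$$
r_j=r(z_j;U_j),\qquad M=s_1\cdots s_N\,Z_{U_1\cup\dots\cup U_N}(z).
$$
The state is \emph{separated} if the $U_j$ are all distinct. In that case
$M=\prod_js_jr_j^{-\lambda}$.

\begin{proposition}\label{sep}
There is a separated state such that $\E\prod_jr_j^{-\lambda}<\infty$ and
$\E[M]=Z_\U(z)$.
\end{proposition}

Some care is needed here. If $r$ is the conformal radius of the outermost
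loop around a point, then $\E[r^{-\lambda}]=\infty$ \cite{SSW}. So one cannot
simply reveal the CLE one generation at a time. We shall reveal only loops
that leave a fixed neighborhood of each point.

The proof of Theorem \ref{main3} has three steps. We first treat a single
point. We then show that a small exploration preserves the expectation of
$M$. Finally, we iterate such explorations until the points are separated.

\subsection{One point}

For a CLE in a domain $U$, $\E[\sigma_\epsilon(z)]=m(\log(r(z;U)/\epsilon))$.
Here $m(t)$ is the expected parity of the number of renewals before time $t$,
for the renewal process with step law (\ref{SSW}). We set $m(t)=1$ for
$t\le0$.

\begin{lemma}\label{one}
We have $e^{\lambda t}m(t)\to c_\kappa$ as $t\to\infty$. In particular,
$|m(t)|\le Ce^{-\lambda t}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Conditioning on the first renewal gives, for $\operatorname{Re}s<0$,
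$$
\int_0^\infty e^{st}m(t)\,dt=\frac{\E[e^{sT}]-1}{s\,(\E[e^{sT}]+1)}
=-\frac1s-\frac{2\cos\pi a}{s\,(\cos\pi\xi(s)-\cos\pi a)}\,.
$$
The first term on the right is the transform of the constant $1$. The second
is meromorphic, and decays faster than any power in vertical strips. Its pole
at $0$ cancels that of the first. Since $1<a<3/2$, its next two poles are at
$\xi=2-a$ and $\xi=a$, that is, at $s=\lambda$ and $s=1-\kappa/8$. Near
$\lambda$ it is asymptotic to
$$
\frac{2(2-a)\cot\pi a}{\pi a\lambda}\cdot\frac1{\lambda-s}
=\frac{c_\kappa}{\lambda-s}\,.
$$
Invert the transform and shift the contour to a vertical line between these
two poles.
\end{proof}

\subsection{One step of the exploration}

\begin{lemma}\label{step}
Let $z_1,\dots,z_N\in\HH$ be distinct, with $|z_j|\ge2$. Run the exploration
of Section \ref{CLE} until the time $\tau$ when its hull first reaches the
unit circle. Then draw the closing chord, if there is one. The value $M^*$ of
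$M$ in the resulting state is integrable, and $\E[M^*]=Z_\HH(z)$.
\end{lemma}

\begin{proof}
The time $\tau$ is bounded. Up to time $\tau$, the processes $W$ and $V$ are
bounded, the points $g_t(z_j)$ stay in a compact set of configurations, and
the $|g_t'(z_j)|$ are bounded above and below. Hence
$M_t=Z_{\HH\setminus H_t}(z)$ is bounded and Lipschitz in $t$ on $[0,\tau]$,
with deterministic constants. Integrability of $M^*$ follows from (\ref{b1})
and (\ref{RZ}).

Fix $\delta>0$ and let $T_0=0$. Let $S_i$ be the first time after $T_{i-1}$
at which $|W-V|=\delta$, and let $T_i$ be the next time at which $W=V$. When
$S_i\le\tau$, let $\hat M_i$ be the value of $M$ after the loop being traced
at time $S_i$ has been closed. This is $M_{T_i}$ if $T_i\le\tau$, and it is
$M^*$ otherwise. By (\ref{short}), the conditional expectation of
$\hat M_i-M_{S_i}$, given the past at time $S_i$, is $O(\delta^2)$. Its
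conditional absolute expectation is bounded, by (\ref{RZ}).

Let $M^\delta=M^*$ if $\tau$ belongs to some $[S_i,T_i]$, and
$M^\delta=M_\tau$ otherwise. Let $\Lambda_\delta$ be the Lebesgue measure of
$\{t\le\tau:|W_t-V_t|\le\delta\}$. Then
$$
M^\delta-M_0=\sum_{i:\,S_i\le\tau}(\hat M_i-M_{S_i})+O(\Lambda_\delta).
$$
The Bessel process spends no time at $0$, so $\E[\Lambda_\delta]\to0$ as
$\delta\to0$. By scaling, $S_i-T_{i-1}$ has conditional mean $c\delta^2$ for
a constant $c>0$. Therefore
$$
c\delta^2\,\E\,\#\{i:T_{i-1}\le\tau\}\le\E[\Lambda_\delta]+c\delta^2\to0 .
$$
It follows that $\E[M^\delta]\to M_0$. Almost surely, $M^\delta=M^*$ for all
small $\delta$. Since $|M^\delta|\le|M^*|+C$, dominated convergence completes
the proof.
\end{proof}

\subsection{Separating the points}

Choose disks $B_j=B(z_j,R)$ with disjoint closures contained in $\U$, and let
$0<\rho<R$. Say that a loop \emph{crosses} at $z_j$ if it meets both
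$B(z_j,\rho)$ and $\p B_j$.

\begin{lemma}\label{cross}
As $\rho\to0$, the probability that some loop of a CLE in $U$ crosses at
$z_j$ tends to $0$, uniformly over simply connected domains with
$z_j\in U\subset\U$.
\end{lemma}

\begin{proof}
The loop soup in $U$ is a subset of the loop soup in $\U$. So the probability
that an outermost loop crosses is at most the probability $p_0(\rho)$ that a
cluster in $\U$ meets both $B(z_j,2\rho)$ and $\p B(z_j,R/2)$, once $\rho$ is
small. We know that $p_0(\rho)\to0$.

Similarly, the outermost loop around $z_j$ is contained in $B_j$ with
probability at least the corresponding probability $p_1$ for $U=\U$. We have
$p_1>0$. Indeed, by conformal invariance it is enough to consider
$f(r)=\PP[\hbox{the outermost loop around $0$ lies in }r\U]$. This is
positive for some $r<1$, and $f(rr')\ge f(r)f(r')$ by scaling and the FKG
inequality for the soup.

Let $U^{(0)}=U$, and let $U^{(n)}$ be the interior of the $n$-th loop around
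$z_j$. If some loop crosses, take one of least generation. Its parent, if it
has one, surrounds points of both $B(z_j,\rho)$ and $\p B_j$ but misses one
of these connected sets. Hence the parent surrounds $z_j$. So the crossing
loop is outermost in some $U^{(n)}\not\subset B_j$. The expected number of
such $n$ is at most $1/p_1$, and the probability in question is at most
$p_0(\rho)/p_1$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{sep}.}
We start from the state $U_1=\dots=U_N=\U$ and iterate the following step.

\smallskip\noindent\emph{The step.}
Let $B_l^*$ be the component of $B_l\cap U_l$ containing $z_l$. If the state
is separated, do nothing. Otherwise, choose $j\ne k$ with $U_j=U_k$. Take a
crosscut of $\U$ that separates $z_j$ from $z_k$ and avoids the closures of
all the $B_l$. It contains a crosscut of $U_j$, and we consider the prime end
at one of its endpoints. A sufficiently small crosscut around this prime end
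misses all the $B_l$, and cuts off a neighborhood that contains no $z_l$.
This neighborhood is disjoint from every $B_l^*$.

Map $U_j$ onto $\HH$ so that the prime end goes to $0$ and the image of the
neighborhood contains $B(0,2)\cap\HH$. Then perform the exploration of Lemma
\ref{step}. The choices can be made measurably. The step produces a new
state, preserves the conditional expectation of $M$, and strictly decreases
$r_j$.

\smallskip\noindent\emph{Integrability.}
Put $d_l=\min\{\rho,\dist(z_l,\p U_l)\}$, so that $d_l\le r_l$. Let $\nu$ be
the number of steps so far in which some $d_l$ has decreased. Before its
closing chord, a step does not touch $B_l^*\supset B(z_l,d_l)$. So $d_l$ can
decrease only if the chord enters $B(z_l,d_l)$. In that case the loop being
closed crosses at $z_l$, since it also has points outside $B_l^*$.

At any stage, the conditional probability that $\nu$ will ever increase again
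is thus at most $p(\rho)$, where $p(\rho)\to0$ by Lemma \ref{cross}. Hence
\begin{equation}\label{geom}
\PP[\nu\ge n]\le p(\rho)^n .
\end{equation}
Fix $\lambda<\beta'<\beta<1-\kappa/8$. Stop the closing chord when it first
enters one of the disks $B(z_l,d_l)$, and apply (\ref{RZ}) to the rest of it.
By Koebe's theorem, the conditional expectation of
$\prod_l(d_l/d_l^{\rm new})^\beta$ is then at most a constant $C_0\ge1$. This
constant depends on the hyperbolic separation of the points in $\U$, but not
on $\rho$. Therefore
$$
\Theta=C_0^{-\nu}\prod_ld_l^{-\beta}
$$
is a supermartingale. Put $q=\beta'/(\beta-\beta')$, and fix $\rho$ so small
that $C_0^qp(\rho)<1$. By H\"older's inequality and (\ref{geom}),
\begin{equation}\label{UI}
\E\prod_ld_l^{-\beta'}\le(\E\,\Theta)^{\beta'/\beta}
\bigl(\E\,C_0^{q\nu}\bigr)^{1-\beta'/\beta}\le C,
\end{equation}
uniformly in the number of steps. Since $|M|\le C\prod_ld_l^{-\lambda}$ by
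(\ref{b1}), the successive values of $M$ are uniformly integrable, and each
has expectation $Z_\U(z)$.

\smallskip\noindent\emph{Limits.}
Consider an infinite sequence of states obtained in this way, with domains
$U_j^n$ and $\sigma$-fields $\G_n$. By (\ref{geom}), $\nu$ and the $d_l$ are
eventually constant. Let $U_j$ be the component of the interior of
$\bigcap_nU_j^n$ containing $z_j$, and let $\G$ be generated by the $\G_n$.
We claim that this is again a state.

The uniformizing maps $\U\to U_j^n$, normalized at $z_j$, converge locally
uniformly to that of $U_j$. Under the $n$-th map, the preimages of the loops
in $U_j^n$ form a CLE in $\U$ that is independent of $\G_n$. In a CLE, the
loops that meet or surround a given compact set lie in a compact set.
Consequently the preimages converge, the signs $s_j$ stabilize, and given
$\G$ the loops meeting $U_j$ form a CLE in $U_j$.

It remains to check independence when points that share a domain for every
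$n$ fall into different limit domains. In the disk picture centered at $z_j$,
the points outside $U_j$ converge to the boundary, along a subsequence.
Remove the outermost loops that meet small neighborhoods of their limits,
together with the interiors of these loops. By local finiteness, this changes
the domain only slightly with high probability. What is left carries a CLE
that is conditionally independent of the loops in those neighborhoods.
Letting $n\to\infty$ and then shrinking the neighborhoods gives the required
independence.

By Lemma \ref{cont}, $M$ converges almost surely to its value in the limit
state. By (\ref{UI}), it also converges in $L^1$. The bounds (\ref{geom}) and
(\ref{UI}), and the supermartingale inequality for $\Theta$, pass to the
limit.

\smallskip\noindent\emph{Termination.}
We can therefore continue the construction through the countable ordinals,
taking a step at each successor and a limit at each limit ordinal. At every
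stage $\E[M]=Z_\U(z)$ and (\ref{UI}) holds. The number $\E\sum_jr_j$ is
nonincreasing. It decreases strictly at the next step unless the state is
almost surely separated. There is no strictly decreasing family of real
numbers indexed by all countable ordinals, so a separated state is reached.
\qed

\subsection{Proof of Theorem \ref{main3} and Corollary \ref{bpz}}

Take the state given by Proposition \ref{sep}. Let $s_j^{\epsilon_j}$ be the
parity of the number of loops around $z_j$ that are not contained in $U_j$
and whose interior has conformal radius greater than $\epsilon_j$. It equals
$s_j$ as soon as $\epsilon_j<r_j$. The domains $U_j$ carry conditionally
independent CLEs, so
$$
\E\Bigl[\prod_j\epsilon_j^{-\lambda}\sigma_{\epsilon_j}(z_j)\Bigm|\G\Bigr]
=\prod_js_j^{\epsilon_j}\,\epsilon_j^{-\lambda}\,
m\bigl(\log(r_j/\epsilon_j)\bigr).
$$
By Lemma \ref{one}, the right side is bounded in absolute value by
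$C\prod_jr_j^{-\lambda}$, and it tends to
$c_\kappa^N\prod_js_jr_j^{-\lambda}=c_\kappa^NM$. Dominated convergence and
Proposition \ref{sep} prove Theorem \ref{main3}. Corollary \ref{bpz} follows
from Proposition \ref{prop}(i). \qed

\end{document}
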